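\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\DeclareMathOperator{\rk}{rk}
\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\ff{\mathbb{F}}
\def\spinc{\mathrm{Spin}^c}
\def\sps{\mathfrak{s}}
\def\spt{\mathfrak{t}}
\def\mm{\mathbf{m}}
\def\HFh{\widehat{HF}}

\begin{document}

\title{Covering spaces and the failure of $\ell^2$-approximation\\ for Heegaard Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lee and Lipshitz suggested that infinite covers of $3$-manifolds might carry an $\ell^2$ version of Heegaard Floer homology. We show that no such theory can satisfy an analogue of L\"uck's approximation theorem, even up to a constant factor. There are closed hyperbolic $3$-manifolds with two towers of finite covers, converging to the same infinite cover, along which the exponential growth rates of $\HFh$ differ by an arbitrarily large factor. We also show that the Floer homology of finite covers in a lifted $\spinc$ structure can count periodic tilings by any set of Wang tiles. It follows that one cannot decide whether this group is nonzero for some finite cover intermediate to a given $\zz^2$-cover.
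\end{abstract}

\section{Introduction}

Ozsv\'ath and Szab\'o \cite{OS1} defined groups $\HFh(Y,\sps)$ and $HF^+(Y,\sps)$ for a closed oriented $3$-manifold $Y$ with a $\spinc$ structure $\sps$. (We use coefficients in $\ff=\zz/2$, and write $\rk Y$ for the total dimension of $\HFh(Y)$.) In \cite{LL}, Lee and Lipshitz lifted Heegaard diagrams to finite covers in order to recover the relative $\qq$-grading on these groups. They ended by proposing a localization theorem for finite covers, and an ``$\ell^2$ Heegaard Floer homology'' for infinite ones. The first proposal has led to Smith-type inequalities, which bound the Floer homology of a cover from below \cite{LT,LM,La}. Much less is known about the second, although Treumann and Wong \cite{TW} have recently studied a limit of sutured Floer homology along a tower of cyclic covers.

The basic link between $\ell^2$-invariants and finite covers is L\"uck's approximation theorem \cite{Lu}. Let $\pi_1(Y)\to G$ be a surjection, and let $Y_H$ denote the cover corresponding to $H\subset G$. A \emph{residual chain} is a nested sequence of finite index normal subgroups $H_k\subset G$ with trivial intersection. L\"uck proved that along every residual chain, $b_i(Y_{H_k})/[G:H_k]$ tends to the $\ell^2$-Betti number of the $G$-cover. Floer homology is multiplicative where Betti numbers are additive, and $\rk Y_H$ is at most exponential in $[G:H]$. So the quantity that an $\ell^2$ theory should compute is the growth rate
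\begin{equation}\label{rate}
\lim_{k\to\infty}\frac{\log\rk Y_{H_k}}{[G:H_k]}.
\end{equation}

We prove that this growth rate is not an invariant of the $G$-cover, even coarsely. For every $\epsilon>0$ we find a closed hyperbolic $Y$ and two residual chains in a free quotient $G$ such that the upper limit in (\ref{rate}) for one chain is less than $\epsilon$ times the lower limit for the other. See Theorem~\ref{main}. The same examples show that the Smith inequality for double covers has no converse: $\rk Y$ does not bound the rank of a double cover of $Y$ (Corollary~\ref{double}).

One might instead fix a $\spinc$ structure on $Y$ and follow its lifts. Here even an abelian deck group allows essentially arbitrary behavior. For any finitely generated $G$ and any finite set of Wang tiles, we construct $(Y,\spt)$ so that the dimension of $HF^+(Y_H)$ in the lift of $\spt$ is exactly the number of tilings of $H\backslash G$. See Theorem~\ref{tiling}. For $G=\zz^2$ this gives an undecidable problem about the Floer homology of $3$-manifolds (Corollary~\ref{undecidable}).

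For the first result we arrange that $\log\rk Y_H$ is controlled by the largest independent set in a Schreier graph of $H$. It is classical that the density of such a set is not determined by the local structure of a graph. The same contrast, between bipartite and non-bipartite graphs of large girth, is behind the dependence of sofic entropy on the sofic approximation; compare \cite{ABL}. For a recent failure of approximation for Fuglede--Kadison determinants, see \cite{Kam}. The Floer-theoretic input is that some Dehn twists do not change $\rk$, as with the Heegaard Floer homology solid tori of \cite{BGW,HRW}. Our new step is to make this happen for one lift of a knot as soon as a neighboring lift is erased. The second result uses the three-dimensional form of Fintushel and Stern's knot surgery \cite{FS}. The infinite covers in our examples are not universal covers, and we do not settle that case.

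The paper is organized as follows. Section~2 collects three estimates for $\rk$. In Section~3 we construct the manifolds, and in Section~4 we prove that their growth rate depends on the tower, postponing one torsion calculation to Section~5. Section~6 treats tilings and depends only on Section~\ref{sec:torsion}. Section~7 lists some questions that remain.

\section{Floer homology and covering spaces}

\subsection{Review of covering Heegaard diagrams}

Let $K$ be a framed knot in a closed oriented $3$-manifold $Z$, and let $Z_m(K)$ denote $m$-surgery on $K$. Let $\rho:\pi_1(Z)\to G$ be a surjection that kills $K$. If $H\subset G$ has index $n$, then the preimage of $K$ in $Z_H$ is a framed link with $n$ components $K_v$, indexed by $v\in H\backslash G$. For $\mm:H\backslash G\to\zz\cup\{\infty\}$, let $Z_H(\mm)$ be the result of $\mm(v)$-surgery on each $K_v$. The coefficient $\infty$ means that $K_v$ is erased. Note that $\rho$ induces a surjection $\pi_1(Z_m(K))\to G$, whose cover corresponding to $H$ is $Z_H(m,\ldots,m)$.

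\begin{lem}\label{uniform}
There is a constant $C$, depending only on the framed knot, such that $\rk Z_H(\mm)\leq C^n$ for every $H$ of index $n$ and every $\mm$ with values in $\{0,\infty\}$.
\end{lem}
\begin{proof}
Take a weakly admissible pointed Heegaard triple subordinate to $K$ \cite[Section 8]{OS1}, \cite[Section 4]{OS3}. It contains curves $\alpha_1,\ldots,\alpha_g$ and $\beta_2,\ldots,\beta_g$ describing the exterior of $K$, a meridian $\beta_\infty$, and a framing curve $\beta_0$. Lift all of these to the cover. Keep every lift of the $\alpha_i$ and of $\beta_2,\ldots,\beta_g$, and at $K_v$ keep only the lift of $\beta_{\mm(v)}$. This is an $n$-pointed diagram for $Z_H(\mm)$.

A nonzero nonnegative periodic domain missing the basepoints would push forward to a triply periodic domain with the same properties. So the lifted diagram is weakly admissible. Its Floer homology is $\HFh(Z_H(\mm)\#^{n-1}(S^1\times S^2))$; see \cite[Section 2]{LL}. It has at most $C^n$ generators, where $C$ is the product over $i$ of the number of intersection points on $\alpha_i$.
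\end{proof}

\subsection{Surgery and nonseparating spheres}

For any framed knot $K\subset Z$ and $N\geq0$, repeated use of the surgery exact triangle \cite{OS2} gives
\begin{equation}\label{triangle}
\rk Z_N(K)\leq\rk Z_0(K)+N\rk Z.
\end{equation}
The last term can sometimes be dropped. The argument is a standard use of twisted coefficients, as in \cite{AP,Ni}.

\begin{lem}\label{sphere}
If $K$ has nonzero algebraic intersection with an embedded sphere $S\subset Z$, then $\rk Z_m(K)$ is independent of $m\in\zz$.
\end{lem}
\begin{proof}
Let $\eta$ be a longitude of $K$, and twist by the Poincar\'e dual of $\eta$, with coefficients in the Novikov field $\Lambda$ over $\ff$. The twisted versions of $\HFh$ for $Z$, $Z_m(K)$ and $Z_{m+1}(K)$ form an exact triangle \cite[Theorem 3.1]{AP}. The first of these vanishes, since $\eta\cdot S\neq0$ \cite[Section 2]{AP}.

The punctured sphere shows that the meridian of $K$ is torsion in the homology of the exterior. In an integer surgery $\eta$ is homologous to a multiple of the meridian, so it is torsion too. The other two groups are therefore the untwisted ones tensored with $\Lambda$, and they are isomorphic.
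\end{proof}

\subsection{Review of torsion}\label{sec:torsion}

Our lower bounds come from Reidemeister torsion, for which our reference is \cite{Tu}. Let $\varphi$ be a homomorphism from $H_1(M)$ to the units of a field. Its torsion $\tau(M,\varphi)$ is defined up to a factor in $\pm\varphi(H_1(M))$, and we write $\doteq$ for equality up to such a factor. We use these facts.
\begin{itemize}
\item Torsion is multiplicative under gluing along tori on which $\varphi$ is nontrivial.
\item A solid torus with core $y$ has torsion $(\varphi(y)-1)^{-1}$. If $\Sigma$ is a closed surface and $t$ is the circle factor, then $\Sigma\times S^1$ has torsion $(\varphi(t)-1)^{-\chi(\Sigma)}$.
\item If $\varphi$ takes values in $\{\pm t^k\}\subset\qq(t)$, then $\tau(M,\varphi)$ is the alternating product of the orders of the twisted homology modules over $\zz[t^{\pm1}]$.
\item If $Y$ is closed and $b_1(Y)\geq2$, there is a finitely supported function $T:\spinc(Y)\to\zz$ with $\tau(Y,\varphi)\doteq\sum_hT(\sps_0+h)\varphi(h)$ for every nontrivial $\varphi$. Here $\sps_0$ is any $\spinc$ structure, and we identify $H_1(Y)$ with $H^2(Y)$. When $c_1(\sps)$ is not torsion, $\chi(HF^+(Y,\sps))=\pm T(\sps)$ \cite[Theorem 1.2]{OS2}.
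\end{itemize}
To pass from $HF^+$ to $\HFh$ we need the following known consequence of the usual adjunction argument.

\begin{lem}\label{Uorder}
Let $\Sigma\subset Y$ be a closed connected oriented surface of genus $g\geq1$ with $\langle c_1(\sps),[\Sigma]\rangle\neq0$. Then $\dim HF^+(Y,\sps)\leq g\dim\HFh(Y,\sps)$.
\end{lem}
\begin{proof}
In $Y\times[0,1]$, join a collar of $Y\times\{0\}$ to a tubular neighborhood of $\Sigma\times\{1/2\}$ by a $1$-handle. This splits the product into two cobordisms along $Y\#(\Sigma\times S^1)$. A $\spinc$ structure on the product is determined by its restriction to $Y$. So the composition law \cite{OS3} factors the identity of $HF^+(Y,\sps)$, $U$-equivariantly, through $HF^+(Y\#(\Sigma\times S^1),\sps\#\sps')$, where $c_1(\sps')$ is dual to a nonzero multiple of the circle factor.

By \cite[Theorem 9.3]{OS4}, $U^g$ annihilates $HF^+(\Sigma\times S^1,\sps')$. By the K\"unneth formula over $\ff[U]$ it annihilates the group of the connected sum, and hence $HF^+(Y,\sps)$. Thus $\dim HF^+(Y,\sps)\leq g\dim\ker U$. Finally, $\HFh(Y,\sps)$ surjects onto $\ker U$.
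\end{proof}

\section{Knots and covering graphs}

Let $F$ be the free group of rank two. Throughout this section we fix a nonempty finite list $S$ of elements of $F$, with repetitions allowed.

\begin{defin}
For $H\subset F$ of finite index, $X_H$ is the graph with vertex set $H\backslash F$ and one edge from $v$ to $vs$ for each vertex $v$ and each entry $s$ of $S$. A set of vertices is \emph{independent} if no two distinct members are adjacent. Let $\alpha(X_H)$ be the largest size of an independent set.
\end{defin}

\subsection{A model knot}\label{sec:model}

Let $\Sigma$ be the boundary of a genus two handlebody, and let $B=\Sigma\times S^1$. The handlebody gives a surjection $\rho:\pi_1(B)\to F$ that kills the circle factor. Let $\gamma\subset\Sigma\times\{\mathrm{pt}\}$ be a nonseparating curve that bounds a disk in the handlebody, and let $V\subset B$ be a tubular neighborhood of $\gamma$. Identify $V$ with the exterior of one component of the Whitehead link. Let $K^0\subset V$ be the other component, oriented arbitrarily, with its Seifert framing from $S^3$.

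Choose a basepoint in $V$. Since $\rho$ kills $\pi_1(V)$, any arc with endpoints in $V$ determines an element of $F$. For each entry $s$ of $S$, choose an arc from $K^0$ to itself representing $s$. Take these arcs to be disjoint, with interiors missing $K^0$. Thicken the arc for $s$ to a disk $D_s$ that meets $K^0$ transversely and positively at the two endpoints of the arc, and nowhere else. Put $h_s=\partial D_s$, and let $P_s$ be a ball neighborhood of $D_s$. Then $K^0\cap P_s$ consists of two arcs.

Let $E$ be the exterior of the standard knot $J\subset S^1\times S^2$ that meets each sphere $\{\mathrm{pt}\}\times S^2$ twice with the same sign. This is the orientable $I$-bundle over the Klein bottle. We have
$$\pi_1(E)=\langle c,d\mid c^2=d^2\rangle,$$
where $cd^{-1}$ is a meridian of $J$ and $c^2$ is a longitude. For each $s$, replace a thin neighborhood of $h_s$ by a copy of $E$. Glue the meridian of $J$ to the longitude of $h_s$ given by $D_s$, and glue $c^2$ to the meridian of $h_s$. Call the resulting manifold $Z$.

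The ball $P_s$ has become a punctured copy $Q_s$ of $S^1\times S^2$. It contains a sphere made of an annulus in $E$ and two coherently oriented copies of $D_s$. Each of the two arcs of $K^0\cap Q_s$ has algebraic intersection $2$ with this sphere. Extend $\rho$ to $\pi_1(Z)$ by killing each $\pi_1(Q_s)$. Then $\rho$ kills $K^0$.

\subsection{Making the knot hyperbolic}\label{sec:hyp}

We quote the following from Kawauchi's theory of imitations; see \cite[Theorem 1.1]{Ka2}, and \cite{Ka1} for the homological property.

\begin{thm}[Kawauchi]
Let $L$ be a nonempty compact proper $1$-submanifold of a compact connected oriented $3$-manifold $M$. Suppose $L$ meets each sphere in $\partial M$ at least three times. Then there is a $1$-submanifold $L^*\subset M$ and a map $q:(M,L^*)\to(M,L)$ with the following properties:
\begin{itemize}
\item As a map of $M$, $q$ is homotopic to the identity relative to $\partial M$.
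\item $q$ is a diffeomorphism between tubular neighborhoods of $L^*$ and $L$. It maps exterior to exterior, inducing an isomorphism on the homology of every covering space.
\item The exterior of $L^*$ is hyperbolic of finite volume, with totally geodesic boundary along its non-toral boundary components.
\end{itemize}
\end{thm}

Cut $(Z,K^0)$ along the spheres $\partial Q_s$, each of which meets $K^0$ four times. Apply the theorem to every piece and reglue. This gives a knot $K\subset Z$ and a map $q:(Z,K)\to(Z,K^0)$. Frame $K$ using $q$. The exterior of $K$ is a union of irreducible, boundary-irreducible, atoroidal and anannular pieces, glued along incompressible four-holed spheres whose complements in the boundaries are incompressible annuli. By Myers' gluing lemma \cite[Lemma 2.1]{My} it has the same four properties. Thurston's hyperbolization and Dehn filling theorems now show that
$$Y_N=Z_N(K)$$
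is hyperbolic for all large $N$. Put $Y_N^0=Z_N(K^0)$. By the Mayer--Vietoris sequence, $q$ extends to a map $Y_N\to Y_N^0$ that is an isomorphism on homology with any local coefficients pulled back from $Y_N^0$.

Each arc of $K$ is homotopic, within its piece and relative to its endpoints, to the corresponding arc of $K^0$. Hence $\rho$ kills $K$, and the intersection numbers with our spheres are unchanged. The pieces $Q_s$ lift homeomorphically to $Z_H$, with one lift for each edge of $X_H$. The lift for the edge from $v$ to $vs$ meets the preimage of $K$ in one arc of $K_v$ and one arc of $K_{vs}$. This proves the following.

\begin{lem}\label{edge}
If $u$ and $v$ are distinct adjacent vertices of $X_H$, then $Z_H$ contains a sphere that has algebraic intersection $2$ with each of $K_u$ and $K_v$, and is disjoint from every other $K_w$. In $Z$ itself, $K$ has algebraic intersection $4$ with a sphere.
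\end{lem}

Finally, let $\psi\in H^1(Z)$ be pulled back from the class dual to $\Sigma$ in $B$. Since $\psi$ vanishes on $K$, it is dual to a closed oriented surface $R$ disjoint from $K$. We regard $R$ as a surface in every $Y_N$. Stabilizing if necessary, assume that every component of $R$ has genus between $1$ and some $g$. Note that $g$ does not depend on $N$.

\section{Proof that the growth rate depends on the tower}

This section is devoted to our main result.

\begin{thm}\label{main}
For every $\epsilon>0$ there is a closed hyperbolic $3$-manifold $Y$, a surjection $\pi_1(Y)\to F$, and residual chains $(H_k)$ and $(H_k')$ in $F$, with $H_k'$ of index two in $H_k$, such that
$$\limsup_{k\to\infty}\frac{\log\rk Y_{H_k}}{[F:H_k]}\;<\;\epsilon\,\liminf_{k\to\infty}\frac{\log\rk Y_{H'_k}}{[F:H'_k]}.$$
\end{thm}

The plan is as follows. Write $Y_{N,H}$ for the cover of $Y_N$ corresponding to $H$. It is obtained by $N$-surgery on one knot for each vertex of $X_H$. Each surgery can multiply the rank by about $N$, but two adjacent surgeries cannot both do so. When $X_H$ is bipartite, half of the surgeries do contribute. When $X_H$ is a good expander, only a small fraction can.

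\begin{prop}\label{upper}
There is a constant $C$, depending only on the framed knot $K$, such that for all $N\geq1$ and all $H$ of index $n$,
$$\rk Y_{N,H}\leq(2C)^nN^{\alpha(X_H)}.$$
\end{prop}
\begin{proof}
Order the vertices as $v_1,\ldots,v_n$. For $I\subset\{v_1,\ldots,v_j\}$, let $\mm_{I,j}$ equal $\infty$ on $I$, equal $0$ on the rest of $\{v_1,\ldots,v_j\}$, and equal $N$ on the remaining vertices. We claim that
\begin{equation}\label{expand}
\rk Y_{N,H}\leq\sum_IN^{|I|}\rk Z_H(\mm_{I,j}),
\end{equation}
where $I$ runs over the independent subsets of $\{v_1,\ldots,v_j\}$. For $j=0$ this is an equality.

Assume (\ref{expand}) for $j$, fix $I$, and let $v=v_{j+1}$. Regard $K_v$ as a framed knot in $M=Z_H(\mm_{I\cup\{v\},j+1})$. Its $N$-surgery is $Z_H(\mm_{I,j})$, and its $0$-surgery is $Z_H(\mm_{I,j+1})$.

Suppose first that $v$ is adjacent to some $u\in I$. The sphere of Lemma~\ref{edge} misses every component on which we have done surgery, since $K_u$ has been erased. So it survives in $M$, and Lemma~\ref{sphere} gives
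$$\rk Z_H(\mm_{I,j})=\rk Z_H(\mm_{I,j+1}).$$
Otherwise $I\cup\{v\}$ is independent, and (\ref{triangle}) gives
$$\rk Z_H(\mm_{I,j})\leq\rk Z_H(\mm_{I,j+1})+N\rk Z_H(\mm_{I\cup\{v\},j+1}).$$
Summing over $I$ proves (\ref{expand}) for $j+1$.

When $j=n$ there are at most $2^n$ terms. By Lemma~\ref{uniform}, each is at most $N^{\alpha(X_H)}C^n$.
\end{proof}

Let $F'\subset F$ be the subgroup of words of even length. From now on we assume that every entry of $S$ has odd length. If $H\subset F'$, then the cosets of $H$ split into equally many even and odd ones, and every edge of $X_H$ joins an even vertex to an odd one. We need the following calculation, which is carried out in Section~5.

\begin{lem}\label{torsion}
Let $N\geq6$ be even, and let $H\subset F'$ have index $n$ in $F$. There is a homomorphism $\varphi:H_1(Y_{N,H})\to\{\pm t^k\}$, whose exponent of $t$ is the intersection number with the preimage $\tilde R$ of $R$, such that
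$$\tau(Y_{N,H},\varphi)\doteq\kappa\,(t-1)^{2n}$$
for some integer $\kappa\geq(N-4)^{n/2}$.
\end{lem}

\begin{prop}\label{lower}
For $N$ and $H$ as in Lemma~\ref{torsion},
$$\rk Y_{N,H}\geq\frac{(N-4)^{n/2}}{ng}.$$
\end{prop}
\begin{proof}
We have $b_1(Y_{N,H})\geq2$, since the fundamental group surjects onto $H$. Each coefficient of $\tau(Y_{N,H},\varphi)$ is a signed sum of the numbers $T(\sps)$, taken over those $\sps$ with a fixed value of $\langle c_1(\sps),[\tilde R]\rangle$. Different coefficients correspond to different values. The highest and lowest coefficients both have absolute value $\kappa$, and at least one of them corresponds to a nonzero value. Therefore
$$\kappa\leq\sum_{\langle c_1(\sps),[\tilde R]\rangle\neq0}\dim HF^+(Y_{N,H},\sps).$$
For each $\sps$ in this sum, $c_1(\sps)$ is nonzero on some component of $\tilde R$. That component has genus at most $ng$. Now apply Lemma~\ref{Uorder}.
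\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Realize $F$ as the finite index subgroup of $SL_2(\zz)$ freely generated by
$$a=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
Let $H_k$ be the kernel of reduction modulo $3^k$ on $F$, and let $H_k'=H_k\cap F'$. Both sequences are residual chains. Since $a^{3^k}\in H_k$ has odd length, $F/H_k'\cong F/H_k\times\zz/2$.

Modulo $4$, the matrices $a$ and $b$ form a basis of a group $(\zz/2)^2$. So $F'$ contains the kernel of reduction modulo $4$, and $H_k'$ is a congruence subgroup. By Selberg's theorem, the Cayley graphs of the groups $F/H_k'$ form an expander family \cite[Chapter 4]{Lub}. That is, there is $\theta\in(0,1)$ such that for every $k$, the operator averaging over $a^{\pm1},b^{\pm1}$ has all eigenvalues at most $\theta$ on functions of mean zero.

Let $A$ be the corresponding operator on $F/H_k$. The spectrum for $F/H_k'$ is the union of the spectra of $A$ and $-A$. Hence $A$ has norm at most $\theta$ on functions of mean zero.

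Choose an odd $m$ with $\theta^m<\epsilon/2$. Let $S$ list all $4^m$ products of $m$ letters from $\{a^{\pm1},b^{\pm1}\}$. These elements have odd length, so they are nontrivial, and $X_{H_k}$ has no loops once $k$ is large. For such $k$, put $n=[F:H_k]$ and let $I$ be an independent set. Then, as in Hoffman's eigenvalue bound,
$$0=\langle A^m1_I,1_I\rangle\geq\frac{|I|^2}{n}-\theta^m|I|.$$
Thus $\alpha(X_{H_k})\leq\theta^mn$.

Construct $K$ from this list $S$, and take $Y=Y_N$ with $N$ even. Propositions~\ref{upper} and~\ref{lower} give
\begin{eqnarray*}
\limsup_{k\to\infty}\frac{\log\rk Y_{H_k}}{[F:H_k]}&\leq&\theta^m\log N+\log 2C,\\
\liminf_{k\to\infty}\frac{\log\rk Y_{H'_k}}{[F:H'_k]}&\geq&\frac12\log(N-4).
\end{eqnarray*}
The constant $C$ does not depend on $N$. For large $N$ the required inequality therefore holds, and $Y$ is hyperbolic.
\end{proof}

\begin{cor}\label{double}
There is a sequence of closed hyperbolic $3$-manifolds, all with the same value of $\rk$, that have double covers of unbounded rank.
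\end{cor}
\begin{proof}
By Lemmas~\ref{sphere} and~\ref{edge}, $\rk Y_N$ is independent of $N$. By Proposition~\ref{lower}, $\rk Y_{N,F'}\geq(N-4)/2g$ for even $N\geq6$.
\end{proof}

\section{The torsion of a bipartite cover}

\begin{proof}[Proof of Lemma \ref{torsion}]
The map $Y_N\to Y_N^0$ of Section~\ref{sec:hyp} lifts to the covers and preserves twisted homology over $\zz[t^{\pm1}]$. So it preserves torsion, and we may work with the cover of $Y_N^0$. We build this cover from $B_H=\tilde\Sigma\times S^1$ in two steps, defining $\varphi$ as we go.

Choose a character $H_1(\Sigma)\to\{\pm1\}$ that sends $\gamma$ to $-1$. Extend it to $B$ by sending the circle factor to $t$, and let $\varphi$ be its pullback to $B_H$. Since $\chi(\tilde\Sigma)=-2n$, the torsion at this stage is $(t-1)^{2n}$.

The first step is $N$-surgery on each $K^0_v$. It replaces the lift of $V$ at $v$ by a copy of $V_N$, the result of $N$-surgery on $K^0\subset V$. We have
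$$H_1(V_N)=\zz\langle y\rangle\oplus(\zz/N)\langle x\rangle,$$
where $y$ is a longitude of $V$ and $x$ is a meridian of $K^0$. The meridian of $V$ is null-homologous in $V_N$. We already have $\varphi(y)=-1$. Since $N$ is even, we may extend $\varphi$ by setting $\varphi(x)=1$ at the even vertices and $\varphi(x)=-1$ at the odd ones. The solid torus being replaced has torsion $\pm1/2$.
\begin{itemize}
\item At an even vertex, $\varphi$ factors through the infinite cyclic cover of $V_N$. The lifts of $K^0$ to the universal cover of $V$ form a chain. Consecutive lifts have linking number $\pm1$, other pairs have linking number $0$, and each row of the linking matrix sums to $N$. The Alexander polynomial of $V_N$ is therefore $\Delta(y)=N\pm(y-2+y^{-1})$, and the torsion is $\Delta(y)/(y-1)$ evaluated at $y=-1$. The replacement multiplies the torsion by $N\mp4$, up to sign.
\item At an odd vertex, write $V_N$ as the union of the Whitehead link exterior and a solid torus whose core is homologous to $x$. The exterior has torsion $(x-1)(y-1)=4$, and the solid torus has torsion $\pm1/2$. The replacement multiplies the torsion by $4$, up to sign.
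\end{itemize}

The second step replaces a neighborhood of each of the $n|S|$ lifts of the curves $h_s$ by $E$. The lift for the edge from $v$ to $vs$ is homologous to the sum of the meridians of $K_v^0$ and $K^0_{vs}$. Exactly one of these vertices is odd, so $\varphi$ sends this lift to $-1$. It sends the meridian of the lift to $1$. We can therefore extend $\varphi$ over $E$ by $c\mapsto1$ and $d\mapsto-1$. Fox calculus on the relator $c^2d^{-2}$ gives
$$\tau(E,\varphi)\doteq\frac{1+\varphi(c)}{\varphi(d)-1}=-1.$$
The solid torus being replaced has torsion $\pm1/2$, so each replacement multiplies the torsion by $2$, up to sign.

The character $\varphi$ is nontrivial on every torus along which we have glued, and its exponent of $t$ is the pullback of $\psi$. Multiplying the factors proves the lemma, with $\kappa=(N\mp4)^{n/2}\,4^{n/2}\,2^{n|S|}$.
\end{proof}

\section{Tilings and lifted $\spinc$ structures}

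Let $G$ be a group with generators $s_1,\ldots,s_r$.

\begin{defin}
A \emph{tile set} is a finite set $W$ in which each tile $w$ has colors $w_i^+$ and $w_i^-$, for $1\leq i\leq r$, drawn from a finite palette. A \emph{tiling} of $H\backslash G$ is a map $f:H\backslash G\to W$ with $f(v)_i^+=f(vs_i)_i^-$ for all $v$ and $i$.
\end{defin}

\begin{thm}\label{tiling}
From a tile set $W$ one can construct a closed oriented $3$-manifold $Y$, a surjection $\pi_1(Y)\to G$, and $\spt\in\spinc(Y)$ with the following property. For every finite index $H\subset G$, with covering map $p:Y_H\to Y$,
$$\dim HF^+(Y_H,p^*\spt)=\#\{\text{tilings of }H\backslash G\}.$$
In particular, $\HFh(Y_H,p^*\spt)\neq0$ if and only if $H\backslash G$ can be tiled.
\end{thm}

We first describe $Y$. Let $\Sigma$ now be a closed oriented surface, of genus $g$, containing disjoint oriented curves $b_1,\ldots,b_r$, a curve $a$, and a curve $e_{i,c}$ for each $i$ and each color $c$. Take their union to have connected complement. Reserve in addition a genus two subsurface with one boundary component, disjoint from all the curves in the construction. Map $\pi_1(\Sigma)$ onto $G$ by recording $s_i$ at each positive crossing of $b_i$.

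For each tile $w$, form a simple closed curve $\gamma_w$ as follows. Start with $a$. For each $i$, band it to $e_{i,w_i^+}$ by a band that misses all the $b_j$. Also band it to a reversed parallel copy of $e_{i,w_i^-}$, by a band that crosses $b_i$ once negatively and misses the other $b_j$. The bands can be chosen disjoint and compatible with orientations, because the complement of the original curves is connected. Note that $\gamma_w$ maps trivially to $G$.

Put the curves $\gamma_w$ in distinct fibers of $\Sigma\times S^1$. Replace a neighborhood of each by a trefoil exterior, gluing the meridian of the trefoil to the longitude given by the fiber, and the Seifert longitude to the meridian of $\gamma_w$. The result is $Y$. Collapsing the trefoil exteriors back to solid tori gives a map $Y\to\Sigma\times S^1$. It induces a surjection $\pi_1(Y)\to G$ and an isomorphism on homology. Since $H_1(Y)$ is torsion-free, we can define $\spt$ by requiring that $c_1(\spt)$ be Poincar\'e dual to twice the class
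$$(g-1)t+a-\sum_w\gamma_w,$$
where $t$ is the circle factor.

Let $H$ have index $n$. The corresponding cover $\tilde\Sigma$ of $\Sigma$ has genus $\tilde g=n(g-1)+1$. It is assembled from copies of $\Sigma$ cut along the $b_i$, indexed by $v\in H\backslash G$. The lifts $a_v$ and $e_{i,c,v}$ are linearly independent in $H_1(\tilde\Sigma)$. The lift of $\gamma_w$ that runs along $a_v$ has class
\begin{equation}\label{class}
\gamma_{w,v}=a_v+\sum_{i=1}^r\left(e_{i,w_i^+,v}-e_{i,w_i^-,vs_i^{-1}}\right).
\end{equation}
The manifold $Y_H$ is obtained from $\tilde\Sigma\times S^1$ by inserting a trefoil exterior along each of these $n|W|$ curves, and it has the same homology as $\tilde\Sigma\times S^1$. Let $HF^+(Y_H|\tilde\Sigma)$ be the sum of the groups $HF^+(Y_H,\sps)$ with $\langle c_1(\sps),[\tilde\Sigma]\rangle=2\tilde g-2$.

\begin{lem}\label{top}
$\dim HF^+(Y_H|\tilde\Sigma)=3^{n|W|}$.
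\end{lem}
\begin{proof}
Cut $Y_H$ along $\tilde\Sigma$, and remove the product of an interval with one lift of the reserved subsurface. This leaves a taut balanced sutured manifold $M$, of which $Y_H$ is a closure in the sense of \cite{KM}. By Lekili's theorem \cite[Theorem 24]{Le}, $HF^+(Y_H|\tilde\Sigma)\cong SFH(M)$.

Move the curves $\gamma_{w,v}$ to distinct levels. Horizontal surfaces then cut $M$ into $n|W|$ pieces, each containing one trefoil exterior, and $SFH$ is multiplicative under such cuts \cite[Proposition 8.6]{Ju}. Decompose each piece along the two vertical product annuli on either side of its curve. Their boundaries are homologically nontrivial, so $SFH$ is unchanged \cite[Proposition 7.18]{FJR}. What remains is a product together with the trefoil exterior with two meridional sutures. Its sutured Floer homology is the knot Floer homology of the trefoil, which has dimension $3$.
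\end{proof}

\begin{proof}[Proof of Theorem \ref{tiling}]
Replacing a solid torus by a knot exterior in this way multiplies the torsion by the Alexander polynomial of the knot. So, in multiplicative notation, the symmetrized torsion of $Y_H$ is
$$\pm(t-2+t^{-1})^{\tilde g-1}\prod_{w,v}\left(\gamma_{w,v}^{-1}-1+\gamma_{w,v}\right).$$
By conjugation symmetry, the coefficient of $h$ is $\pm T(\sps)$, where $c_1(\sps)$ is dual to $2h$.

Expand the part of top degree in $t$. It has $3^{n|W|}$ terms, indexed by the choices of $\delta_{w,v}\in\{0,1,2\}$. The term for $\delta$ has sign $(-1)^{\sum\delta_{w,v}}$ and class
$$h(\delta)=(\tilde g-1)t+\sum_{w,v}(\delta_{w,v}-1)\gamma_{w,v}.$$
By (\ref{class}), the coefficients of the $a_v$ in $h(\delta)$ determine $\sum\delta_{w,v}$. Hence terms in the same class have the same sign, and nothing cancels. The absolute values of the Euler characteristics of the summands of $HF^+(Y_H|\tilde\Sigma)$ therefore add up to $3^{n|W|}$. By Lemma~\ref{top} this is the total dimension. So every summand has dimension equal to the number of $\delta$ in its class.

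The class of $p^*\spt$ is the transfer of the class of $\spt$, namely
$$(\tilde g-1)t+\sum_va_v-\sum_{w,v}\gamma_{w,v}.$$
Thus $\dim HF^+(Y_H,p^*\spt)$ is the number of solutions of $\sum\delta_{w,v}\gamma_{w,v}=\sum a_v$. Comparing coefficients of $a_v$ shows that for each $v$ there is one tile $f(v)$ with $\delta_{f(v),v}=1$, and that all the other $\delta_{w,v}$ vanish. Comparing coefficients of the $e_{i,c,v}$ then gives $f(v)_i^+=f(vs_i)_i^-$. Conversely, every tiling gives a solution.

The last assertion holds because $\HFh$ and $HF^+$ vanish in the same $\spinc$ structures \cite{OS2}.
\end{proof}

For example, take $G=\zz$ and colors $0$ and $1$. Use two tiles with $(w^-,w^+)=(0,1)$ and two with $(w^-,w^+)=(1,0)$. In the $n$-fold cyclic cover, $HF^+(Y_H,p^*\spt)$ has dimension $2^{n+1}$ if $n$ is even and vanishes if $n$ is odd. So it grows exponentially along the tower of degrees $2^k$, and is identically zero along the tower of degrees $3^k$.

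\begin{cor}\label{undecidable}
No algorithm takes as input a triangulated closed oriented $3$-manifold $Y$, a $\spinc$ structure $\spt$, and a surjection $\pi_1(Y)\to\zz^2$, and decides whether $\HFh(Y_H,p^*\spt)\neq0$ for some finite index $H\subset\zz^2$.
\end{cor}
\begin{proof}
The construction in Theorem~\ref{tiling} is effective. Such an algorithm would therefore decide whether a set of Wang tiles admits a doubly periodic tiling of the plane. Gurevich and Koryakov \cite{GK} proved that this is impossible.
\end{proof}

\section{Directions for future research}

The most interesting remaining case of (\ref{rate}) is that of the universal cover of a closed hyperbolic $3$-manifold. Our argument relies on the core of the surgery lifting homeomorphically to every cover in the tower, so it does not apply there. We do not know whether the growth rate along a residual chain in $\pi_1(Y)$ depends only on the volume of $Y$.

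The proof of Theorem~\ref{main} also relies on expansion. For an amenable deck group the density of the largest independent set does not depend on the tower. It is possible that the limit (\ref{rate}) for the total rank is then always well defined, although Theorem~\ref{tiling} shows that the analogous statement for a single $\spinc$ structure is false.

Finally, Theorem~\ref{tiling} identifies the growth of Floer homology with the growth of periodic points in a subshift of finite type. This suggests that a Floer theory for infinite covers should be modeled on sofic entropy, with the approximating sequence as part of the data, rather than on von Neumann dimension.

\end{document}
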